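\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sine}{\mathrm{Sine}}

\title{Bulk universality for polynomials in Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the local eigenvalue statistics of an arbitrary self-adjoint polynomial in independent complex Wigner matrices, at every fixed energy outside a finite set. The bulk limit is the GUE sine process, unless the polynomial is a function of another one of lower degree, in which case it is a superposition of independent sine processes. For real symmetric Wigner matrices, all three of Dyson's classes occur. An induction on scales gives a local law down to the level $1/n$. Equidistribution of the eigenvector weights then reduces a matrix self-consistent equation to a scalar one.
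\end{abstract}

\section{Introduction}
Let $X=(X_1,\ldots,X_m)$ be independent $n\times n$ Wigner matrices, and let $P$ be a nonconstant self-adjoint polynomial in $m$ noncommuting variables. The eigenvalues $\lambda_j$ of $P(X)$ are encoded by the Stieltjes transform
\[s_n(z)=\frac1n\sum_j\frac1{\lambda_j-z},\qquad z=E+i\eta,\]
which resolves the spectrum near $E$ on the scale $\eta$. For fixed $\eta>0$, it converges to the Stieltjes transform $s_P$ of the law $\mu_P$ of $P$ evaluated at free semicircular variables. This is due to Voiculescu and Dykema; see \cite[Chapter 5]{AGZ}. Moreover, there are no outlying eigenvalues \cite{HT}, \cite{A1}.

Less is known on smaller scales. Anderson \cite{A2} proved a local law for $X_1X_2+X_2X_1$. Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved a local law for $\eta\ge n^{-1+\epsilon}$, assuming that the solution of an associated matrix equation is bounded and stable. They verified these assumptions for homogeneous quadratic polynomials and for symmetrized products.

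Individual eigenvalues appear at $\eta\sim1/n$. For a single Wigner matrix their statistics are those of the Gaussian ensembles; see \cite{EY}. Figalli and Guionnet \cite{FG} proved universality for polynomials in invariant ensembles that are small perturbations of one variable. Other results concern special models, such as sums of unitarily invariant matrices \cite{CL} and products of Ginibre matrices \cite{LWZ}. Recently Bourgade and Huang \cite{BH} showed that the sine processes are characterized by their loop equations, and applied this to Wigner matrices and random regular graphs. We know of no earlier result on the local statistics of a general polynomial, even in GUE matrices.

This paper solves that problem in the bulk. There is one obstruction to universality. Call $P$ \emph{decomposable} if $P=f(Q)$ for a polynomial $Q$ and a one-variable polynomial $f$ of degree at least two. Then $f$ can fold different parts of the spectrum of $Q(X)$ onto each other. Call $E\in\R$ \emph{regular} for $P$ if $P-E$ is not a product of two nonconstant polynomials, and $\limsup_{\eta\downarrow0}\Im s_P(E+i\eta)>0$. Write $\Sine_\beta(\rho)$ for the bulk limit of the Gaussian $\beta$-ensemble, scaled to have intensity $\rho$, and set
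\[\Xi_{n,E}=\sum_j\delta_{n(\lambda_j-E)}.\]
Convergence of point processes is in law, for the vague topology.

\begin{theorem}\label{thm:main}
Let $X_1,\ldots,X_m$ be independent complex Wigner matrices.
\begin{enumerate}
\item[(a)] If $P$ is indecomposable, all but finitely many points of the support of $\mu_P$ are regular. Near every regular $E$, the measure $\mu_P$ has a positive analytic density $\rho_P$, and $\Xi_{n,E}$ converges to $\Sine_2(\rho_P(E))$.
\item[(b)] In general, $P=f(Q)$ with $f$ real and $Q$ self-adjoint and indecomposable. For all but finitely many $E$, the process $\Xi_{n,E}$ converges to the superposition of independent processes
\[\Sine_2\big(\rho_Q(t)/|f'(t)|\big),\qquad t\in f^{-1}(E)\cap\operatorname{supp}\mu_Q.\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:real}
Let $X_1,\ldots,X_m$ be independent real Wigner matrices, and let $P$ be indecomposable. For all but finitely many $E$ in the support of $\mu_P$, the process $\Xi_{n,E}$ converges to one of
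\[\Sine_1(\rho_P(E)),\qquad\Sine_2(\rho_P(E)),\qquad\Sine_4(\rho_P(E)/2)\text{ with every point doubled}.\]
The case is decided by the finite linear system \eqref{eq:conj}, and all three occur. If $P$ has real coefficients, the limit is $\Sine_1(\rho_P(E))$ at every regular $E$.
\end{theorem}

In a product of two linear polynomials, the matrix of quadratic coefficients has rank one. Hence the theorems contain the following statement, which covers the anticommutator.

\begin{corollary}
Let $P=\sum a_{ij}x_ix_j+\sum b_ix_i$ be self-adjoint, with $(a_{ij})$ of rank at least two, and let $\limsup_{\eta\downarrow0}\Im s_P(E+i\eta)>0$. Then $\Xi_{n,E}$ converges to $\Sine_2(\rho_P(E))$ for complex Wigner matrices, and to $\Sine_1(\rho_P(E))$ if the matrices and the coefficients are real.
\end{corollary}

\begin{rmk}
A polynomial is indecomposable as soon as its part of top degree is not a scalar multiple of a proper power. The theorems involve no averaging in $E$ and no matching of moments beyond the second. They do not describe the exceptional energies, such as the edges, and they give no rate of convergence.
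\end{rmk}

Our local law uses an inductive argument like that of Sosoe and Wong \cite{SW} for the tridiagonal model of the Gaussian $\beta$-ensemble. There, Schur's formula gives an equation for a weighted transform $\sum_jq_j^2/(\lambda_j-z)$ rather than for $s_n$. The weights are so evenly distributed that the two can be exchanged, and the resulting scalar equation is carried from one scale to the next. We also replace $P(X)$ by a model that is linear in independent variables, and Schur's formula again gives an equation for a weighted transform. Our weights are matrices, and unlike those of \cite{SW} they have no explicit law. The main point is that all the weights near a regular energy are nevertheless asymptotically equal. The exchange is therefore valid even at $\eta\sim1/n$, where it produces the loop equations of \cite{BH}.

Section \ref{sec:free} treats the deterministic limit. It shows that the boundedness and stability assumed in \cite{EKN} hold for our linear model at every regular energy. Section \ref{sec:induction} contains the induction on scales. In Section \ref{sec:sine} we deduce Theorem \ref{thm:main} from an estimate for the weights, which is proved in Section \ref{sec:weights}. Section \ref{sec:real} treats real matrices. The linear model is constructed in the Appendix.

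\section{Notation}
\begin{defn}
A \emph{Wigner matrix} is a Hermitian $n\times n$ matrix $Y$ such that the variables $\sqrt n\,Y_{ab}$, $a\le b$, are independent and centered, with all moments finite and $\E|Y_{12}|^2=1/n$. These variables have one law for $a<b$ and one for $a=b$, neither depending on $n$. The matrix is \emph{real} if its entries are real, and \emph{complex} if $\Re Y_{12}$ and $\Im Y_{12}$ are independent with equal variances.
\end{defn}

The $X_i$ may have different laws. An event has \emph{overwhelming probability} if its complement has probability $O(n^{-p})$ for every $p$. It is standard that $\|X\|=\max_i\|X_i\|$ is bounded in every $L^p$, and is at most $3$ with overwhelming probability.

\begin{defn}
Let $\ell_1,\ldots,\ell_m$ be the left creation operators on the full Fock space over $\C^m$, so that $\ell_i^*\ell_j=\delta_{ij}$. The \emph{free semicircular variables} are $\xi_i=\ell_i+\ell_i^*$, and $\tau$ is the vacuum state.
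\end{defn}

The state $\tau$ is a faithful trace on the $C^*$-algebra generated by $\xi$, and no nonzero polynomial vanishes at $\xi$. Polynomials have complex coefficients, and $x_i^*=x_i$. A nonconstant polynomial is \emph{irreducible} if it is not a product of two nonconstant ones. We use the following known results.

\begin{theorem}\label{thm:known}
Let $b$ be a nonconstant polynomial.
\begin{enumerate}
\item[(i)] \emph{(\cite[Theorem 5.4.2]{AGZ}, \cite{A1})} $\E\,n^{-1}\tr b(X)\to\tau(b(\xi))$, and $\|b(X)\|\to\|b(\xi)\|$ in probability.
\item[(ii)] \emph{(Shlyakhtenko and Skoufranis \cite{SS})} If $b=b^*$, then $s_b$ is an algebraic function.
\item[(iii)] \emph{(Bergman \cite{B})} The polynomials commuting with $b$ form an algebra $\C[Q]$ generated by one polynomial $Q$.
\item[(iv)] \emph{(Vol\v{c}i\v{c} \cite{V})} If $b$ is indecomposable, then $b-z$ is irreducible for all but finitely many $z\in\C$.
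\end{enumerate}
\end{theorem}

A Nevanlinna function is an analytic map of the upper half-plane into its closure, extended by $\sigma(\bar w)=\overline{\sigma(w)}$. It is \emph{particle-generated} if its representing measure is a locally finite sum of unit masses, possibly with repetitions.

\begin{theorem}[Bourgade and Huang \cite{BH}]\label{thm:BH}
Let $\beta>0$ be rational. Let $\sigma$ be a random particle-generated Nevanlinna function whose values have moments of all orders. Suppose that for all $p\ge0$ and $w,w_1,\ldots,w_p\in\C\setminus\R$,
\begin{multline}\label{eq:BH}
\E\Big[\Big(\frac{2-\beta}{\beta}\sigma'(w)+\sigma(w)^2+1\Big)\prod_{h=1}^p\sigma(w_h)\\
+\frac2\beta\sum_{h=1}^p\partial_{w_h}\frac{\sigma(w)-\sigma(w_h)}{w-w_h}\prod_{h'\ne h}\sigma(w_{h'})\Big]=0.
\end{multline}
Then the poles of $\sigma$ have the law $\Sine_\beta(1/\pi)$.
\end{theorem}

\begin{defn}
A \emph{pencil} is a nonzero expression $K_0-\sum_{i=1}^mK_ix_i$ with $d\times d$ matrices $K_i$. It is \emph{irreducible} if
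\[\dim(K_0U+K_1U+\cdots+K_mU)>\dim U\]
for every subspace $U\subset\C^d$ other than $0$ and $\C^d$.
\end{defn}

Irreducibility is an open condition on the coefficients, by compactness of the Grassmannians. The next lemma provides our matrix model. We put $J=e_1e_1^*$ and omit tensor products with the identity.

\begin{lemma}\label{lem:lin}
Let $Q$ be nonconstant and self-adjoint. There are a pencil $L=K_0-\sum K_ix_i$ with Hermitian coefficients, a column $r$ of $d$ linearly independent polynomials with $r_1=1$, and a self-adjoint $d\times d$ matrix $N$ of polynomials, such that $Lr=Qe_1$ and
\begin{equation}\label{eq:lin}
(L-zJ)^{-1}=r(Q-z)^{-1}r^*+N
\end{equation}
at all bounded self-adjoint operators and nonreal $z$. There is $c_Q\ne0$ such that, for all tuples $Y$ of complex $n\times n$ matrices and all $z\in\C$,
\begin{equation}\label{eq:det}
\det(L(Y)-zJ)=c_Q^n\det(Q(Y)-z),
\end{equation}
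and the two matrices have kernels of equal dimension. If $E\in\R$ and $Q-E$ is irreducible, so is the pencil $L-EJ$. If $Q$ has real coefficients, so does $L$.
\end{lemma}

From now on $Q$ and $L$ are as in the lemma, and $\lambda_j$, $s_n$, $\Xi_{n,E}$ refer to $Q(X)$. Let $u_j$ be orthonormal eigenvectors of $Q(X)$, and let $v_j=r(X)u_j$, with components $v_j(a)\in\C^d$, $1\le a\le n$. The matrix $G(z)=(L(X)-zJ)^{-1}$ has $d\times d$ blocks
\begin{equation}\label{eq:spec}
G_{ab}=\sum_j\frac{v_j(a)v_j(b)^*}{\lambda_j-z}+N(X)_{ab}.
\end{equation}
Define the weighted transform and the weights by
\[g=\frac1n\sum_aG_{aa},\qquad W_{jk}=\sum_av_j(a)v_k(a)^*.\]
Then $s_n=\tr Jg$. For a $d\times d$ matrix $R$, we write $|R|$ for the trace norm, $\Re R$ and $\Im R$ for the Hermitian real and imaginary parts, and
\[S[R]=\sum_{i=1}^mK_iRK_i,\qquad K(z)=K_0-zJ.\]
Constants $C$ may depend on $Q$, the energies and the laws of the entries, but not on $n$ or $\eta$.

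\section{The self-consistent equation in the free limit}\label{sec:free}
For $\eta>0$, let $M(z)=(\mathrm{id}\otimes\tau)(L(\xi)-zJ)^{-1}$, so that $s_Q=\tr JM$. The orthogonal complement of the vacuum consists of $m$ copies of the Fock space, and Schur's formula gives the well-known equation
\begin{equation}\label{eq:MDE}
M^{-1}=K(z)-S[M].
\end{equation}
Every solution of \eqref{eq:MDE}, also for real $z$, satisfies
\begin{equation}\label{eq:cons}
MK(z)=1+\sum_{i=1}^m(MK_i)^2,\qquad \Im M=M(\eta J+S[\Im M])M^*.
\end{equation}
By \eqref{eq:lin}, the entries of $\Im M(z)$ are $\eta\,\tau(r_\alpha|Q-z|^{-2}r_{\alpha'}^*)$, evaluated at $\xi$. The $r_\alpha$ are linearly independent, so $\Im M(z)$ is positive definite. We show that the equation remains well behaved on the real axis.

\begin{proposition}\label{prop:free}
Let $E$ be regular for $Q$. Then $M(z)$ extends analytically to a neighborhood of $E$, the matrix $\Im M(E)$ is positive definite, and the map $R\mapsto R-M(E)S[R]M(E)$ is invertible. In particular, $\mu_Q$ has a positive analytic density near $E$.
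\end{proposition}

The proof uses three lemmas. The first is a version of Schur's lemma.

\begin{lemma}\label{lem:schur}
Let $A,A'$ be irreducible $d\times d$ pencils. The pairs of constant matrices $(T,T')$ with $AT=T'A'$ form a space of dimension at most one. In a nonzero pair, both matrices are invertible.
\end{lemma}
\begin{proof}
The coefficients of $A'$ map $\ker T$ into $\ker T'$, and those of $A$ map the range of $T$ into the range of $T'$. If $T$ were neither zero nor invertible, $T'$ would have both a larger kernel and a larger range than $T$, which is impossible. The ranges of the coefficients of an irreducible pencil span $\C^d$. So $T=0$ forces $T'=0$, and $T'$ is invertible if $T$ is. Finally, any two pairs have a nontrivial linear combination with $T$ singular, and this combination vanishes.
\end{proof}

Call a solution $M$ of \eqref{eq:MDE} at real $z=E$ \emph{nonreal} if $\Im M$ is nonzero and semidefinite, of either sign. Then $M^*$ is also a nonreal solution. We write $\Gamma=\pm\Im M\ge0$, so that $\Gamma=MS[\Gamma]M^*$. The Cauchy--Schwarz argument in part (b) below is familiar from the theory of finitely correlated states \cite{FNW}.

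\begin{lemma}\label{lem:fixed}
Let $L,L'$ be pencils of the same size as in Lemma \ref{lem:lin}, with $L-EJ$ and $L'-E'J$ irreducible. Let $M,M'$ be nonreal solutions of the corresponding equations.
\begin{enumerate}
\item[(a)] $\Gamma$ and $\Gamma'$ are positive definite.
\item[(b)] Suppose that $R\ne0$ and
\begin{equation}\label{eq:fixed}
R=\sum_{i=1}^mMK_iRK_i'M'^*.
\end{equation}
Then $T=R\Gamma'^{-1}$ is invertible, and $M(L-EJ)T=TM'(L'-E'J)$.
\item[(c)] If $L'=L$ in (b), then $E'=E$, $M'=M$, and $R$ is a multiple of $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A subspace $U$ invariant under $MK_1,\ldots,MK_m$ is invariant under $MK(E)$, by \eqref{eq:cons}. All coefficients of $L-EJ$ then map $U$ into $M^{-1}U$, so $U$ is $0$ or $\C^d$. The range of $\Gamma=\sum_iMK_i\Gamma(MK_i)^*$ is such a subspace, and is nonzero.

(b) Put
\[Y_i=\Gamma^{-1/2}MK_i\Gamma^{1/2},\quad Z_i=\Gamma'^{-1/2}M'K'_i\Gamma'^{1/2},\quad \tilde R=\Gamma^{-1/2}R\Gamma'^{-1/2}.\]
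Then $\sum Y_iY_i^*=\sum Z_iZ_i^*=1$ and $\tilde R=\sum Y_i\tilde RZ_i^*$. Normalize $\tilde R$ to have operator norm one, and let $U=\ker(1-\tilde R^*\tilde R)\ne0$. For a unit vector $y\in U$,
\[1=\sum_i\langle Y_i^*\tilde Ry,\tilde RZ_i^*y\rangle\le\Big(\sum_i\|\tilde RZ_i^*y\|^2\Big)^{1/2}\le1.\]
Equality forces $Z_i^*y\in U$ and $\tilde RZ_i^*y=Y_i^*\tilde Ry$. By the proof of (a), the $Z_i$, and hence the $Z_i^*$, have no common invariant subspace other than $0$ and $\C^d$. So $U=\C^d$, the matrix $\tilde R$ is unitary, and $Y_i\tilde R=\tilde RZ_i$. This says that $MK_iT=TM'K_i'$ for $i\ge1$. The identity for the constant coefficients follows from \eqref{eq:cons}.

(c) By (b) and \eqref{eq:det}, there is a constant $c$ such that
\[\det(Q(Y)-E)=c^n\det(Q(Y)-E')\]
for all $n$ and all complex $n\times n$ tuples $Y$. For $n\ge\deg Q$, take $Y_ie_a=t_{ia}e_{a+1}$, with $a\in\mathbb Z/n\mathbb Z$. The part of $Q$ of top degree maps $e_a$ to $e_{a+\deg Q}$ times a nonzero polynomial in the weights, so it is invertible for generic weights. Replacing $Y$ by $tY$ and letting $t\to\infty$ gives $c^n=1$. This holds for all large $n$, so $c=1$. Taking $n=1$ and $Y=0$ gives $E=E'$.

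By Lemma \ref{lem:schur}, the pair $(T,M^{-1}TM')$ is now a multiple of $(1,1)$. Thus $T$ is a scalar and $M'=M$.
\end{proof}

The last step of the next proof is a direct form of the properness of orbits of stable quiver representations; compare \cite{K}.

\begin{lemma}\label{lem:bounded}
If $L-EJ$ is irreducible, then $M(z)$ stays bounded as $z\to E$ in the upper half-plane.
\end{lemma}
\begin{proof}
Let $B=(\Im M)^{1/2}$ and $A=B^{-1}M$. By \eqref{eq:cons}, the matrices $Y_i=AK_iB$ satisfy $\sum Y_iY_i^*\le1$, and $AK(z)B=1+\sum Y_i^2$. So all coefficients of $A(L-zJ)B$ are bounded. This proves the lemma if $d=1$. Assume $d\ge2$.

Differentiating \eqref{eq:MDE} in $z$ gives $\tr M^{-1}\dot M=s_Q+\tr S[M]\dot M$. Therefore
\[\log|\det M|=\frac12\Re\tr MS[M]-\int\log|x-z|\,\mu_Q(\mathrm dx)+\text{const}.\]
Here $\tr MS[M]=\sum\tr Y_i^2$ is bounded, and the integral is bounded above near $E$. Hence $|\det A\det B|\ge1/C$.

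Take any sequence $z\to E$. Write singular value decompositions $A=U_1\operatorname{diag}(a)U$ and $B=V\operatorname{diag}(b)V_1$, with $a$ and $b$ decreasing. Along a subsequence, $U$ and $V$ converge. Let $1\le k<d$. By irreducibility, the limit of $U(L-zJ)V$ does not vanish on the block formed by the first $k$ rows and the first $d-k$ columns. It follows that $a_kb_{d-k}\le C$. Multiplying over $k$ and using the lower bound on the determinant, we get $a_db_d\ge1/C$. Consequently
\[\|M\|\le a_1b_1\le\frac{(a_1b_{d-1})(a_{d-1}b_1)}{a_db_d}\le C.\]
Every sequence thus has a subsequence along which $M$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
By regularity and Lemma \ref{lem:bounded}, $M(z)$ converges along some sequence $z\to E$ to a nonreal solution $M$ with $\Im M\ge0$. Lemma \ref{lem:fixed}(a) gives $\Im M>0$. Since $M^*\ne M$, part (c) with $M'=M^*$ shows that $R=MS[R]M$ has no nonzero solution. By the implicit function theorem, the solutions of \eqref{eq:MDE} near $(E,M)$ form the graph of an analytic function of $z$. In a small upper half-disc about $E$, the set where this function equals $M(z)$ is nonempty, open and closed. So the function extends $M(z)$.
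\end{proof}

\section{From order one to $1/n$: induction on scales}\label{sec:induction}
We need a local law that loses no power of $\log n$ at the bottom scale.

\begin{proposition}\label{prop:local}
Let $E$ be regular, and let the $X_i$ be real or complex. There is $\eta_*>0$ such that, for all $p\ge1$, all $a$, and $z=E+i\eta$ with $1/n\le\eta\le\eta_*$,
\[\E|g(z)-M(z)|^p\le C_p(n\eta)^{-p/2},\qquad \E|G_{aa}(z)|^p\le C_p.\]
\end{proposition}

As in \cite{SW}, the law at one scale bounds the error in Schur's formula at the next. The use of monotonicity to carry moments between scales follows \cite{CMS}.

We begin with two deterministic facts. By \eqref{eq:spec},
\[\eta\sum_j\frac{\|v_j(a)\|^2}{|\lambda_j-z|^2}=\tr\Im G_{aa}\le|G_{aa}|.\]
Therefore
\begin{equation}\label{eq:mono}
|\partial_\eta G_{ab}|\le\eta^{-1}|G_{aa}|^{1/2}|G_{bb}|^{1/2},\qquad|\partial_\eta g|\le\eta^{-1}|g|.
\end{equation}
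In particular, $\eta|G_{aa}|$ and $\eta|g|$ are nondecreasing in $\eta$. Also, \eqref{eq:lin} gives
\begin{equation}\label{eq:crude}
\|G\|\le C(1+\|X\|)^C/\eta,\qquad\eta\le1.
\end{equation}

\begin{lemma}\label{lem:ups}
Define $\Upsilon_a$ by $G_{aa}^{-1}=K(z)-S[g]-\Upsilon_a$. For fixed $C_0$ and $1/n\le\eta\le1$,
\[\E\big[|\Upsilon_a|^p;\ \|X\|\le3,\ |g|\le C_0\big]\le C_p(n\eta)^{-p/2}.\]
\end{lemma}
\begin{proof}
Let $\hat G$ be the analogue of $G$ after row and column $a$ are removed from every $X_i$. Put $\hat g=n^{-1}\sum_{b\ne a}\hat G_{bb}$. Schur's formula reads
\[G_{aa}^{-1}=K(z)-\sum_iK_i(X_i)_{aa}-\sum_{i,i'}\sum_{b,c\ne a}(X_i)_{ab}\,K_i\hat G_{bc}K_{i'}\,(X_{i'})_{ca}.\]
Given the minors, the last sum has mean $S[\hat g]$. By the standard moment inequality for quadratic forms in independent variables, its fluctuation has $L^p$ norm at most $C_pn^{-1}\|\hat G\|_{\mathrm{HS}}$.

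Extend $\hat G$ by zero. Then $G-\hat G$ has rank at most $d$, and norm at most $C/\eta$ if $\|X\|\le3$. In that case $|g-\hat g|\le C/(n\eta)$. The event in the lemma is therefore contained in the event that the minors have norm at most $3$ and $|\hat g|\le C$. This event depends only on the minors. On it, \eqref{eq:lin} gives
\[\|\hat G\|_{\mathrm{HS}}^2\le Cn(1+\eta^{-1}\Im\tr J\hat g)\le Cn/\eta.\]
Since $(X_i)_{aa}$ is $O(n^{-1/2})$ in $L^p$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
With $R=g-M$, we have
\[(K(z)-S[g])g-1=M^{-1}(R-MS[R]M)-S[R]R.\]
The left side equals $n^{-1}\sum_a\Upsilon_aG_{aa}$. By Proposition \ref{prop:free}, there are $\delta>0$ and $\eta_*\in(0,1/2)$ such that, if $\eta\le2\eta_*$ and $|g-M|\le\delta$, then
\begin{equation}\label{eq:stab}
|g-M|\le\frac Cn\sum_a|\Upsilon_a||G_{aa}|,\qquad\text{and}\qquad|G_{aa}|\le C\ \text{ if }|\Upsilon_a|\le\delta.
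\end{equation}

Fix $\theta\in(1/2,1)$ close to $1$. Choose scales $\eta_k=\theta^k\eta_0$, $0\le k\le k_*$, with $\eta_0\in(\eta_*,2\eta_*]$ and $\eta_{k_*}=\eta$. Let $\Omega_k$ be the event that $\|X\|\le3$ and that $|g-M|\le\delta/2$ at the scales $\eta_0,\ldots,\eta_k$.

First, $\Omega_0$ has overwhelming probability. Indeed, for a polynomial $b$, setting one row and column of every $X_i$ to zero changes $b(X)$ by a matrix of bounded rank. It therefore changes $n^{-1}\tr b(X)$ by at most $C(1+\|X\|)^C/n$. By Burkholder's inequality, $n^{-1}\tr b(X)$ is within $O(n^{-1/2})$ of its mean in every $L^p$. Now use Theorem \ref{thm:known}(i) and approximate $(x-z)^{-1}$ in \eqref{eq:lin} by polynomials. Finitely many polynomials suffice for all choices of $\eta_0$.

Let $k\ge1$. If $\theta$ is close enough to $1$, then \eqref{eq:mono} shows that $|g-M|\le\delta$ at scale $\eta_k$ on $\Omega_{k-1}$. For $1\le l\le k$, monotonicity, \eqref{eq:stab} and Lemma \ref{lem:ups} give
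\begin{equation}\label{eq:tailG}
\PP\big(\Omega_{l-1},\ |G_{aa}(E+i\eta_k)|>C\eta_l/\eta_k\big)
\le\PP\big(\Omega_{l-1},\ |\Upsilon_a(E+i\eta_l)|>\delta\big)\le C_p(n\eta_l)^{-p}.
\end{equation}
Here $n\eta_l\ge\eta_l/\eta_k$ and $p$ is arbitrary. Values larger than $C\eta_1/\eta_k$ are controlled by \eqref{eq:crude}. Thus $G_{aa}(E+i\eta_k)\mathbf 1_{\Omega_{k-1}}$ is bounded in every $L^p$, uniformly in $k$. By \eqref{eq:stab} and H\"older's inequality, at scale $\eta_k$ we get
\begin{equation}\label{eq:step}
\E\big[|g-M|^p;\Omega_{k-1}\big]\le C_p(n\eta_k)^{-p/2}.
\end{equation}
Hence $\PP(\Omega_{k-1}\setminus\Omega_k)\le C_p(n\eta_k)^{-p}$ for every $p$. Summing a geometric series gives $\PP(\Omega_k^c)\le C_p(n\eta_k)^{-p}$.

We may now drop $\Omega_{l-1}$ from the left side of \eqref{eq:tailG}, at the cost of enlarging $C_p$. This proves the bound on $G_{aa}$, and so bounds all moments of $g$. The bound on $g-M$ follows from \eqref{eq:step}, with the Cauchy--Schwarz inequality on $\Omega_{k_*-1}^c$.
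\end{proof}

\section{The sine process at level $1/n$}\label{sec:sine}
For a regular energy $E$, write
\[M=M(E),\qquad\Gamma=\Im M,\qquad\gamma=\tr J\Gamma=\pi\rho_Q(E),\qquad\kappa=\tr\Gamma S[\Gamma]>0.\]
The goal of this section is the following.

\begin{theorem}\label{thm:joint}
Let the $X_i$ be complex, and let $E_1,\ldots,E_\nu$ be distinct regular energies for $Q$. Then the processes $\Xi_{n,E_l}$ converge jointly to independent processes $\Sine_2(\rho_Q(E_l))$.
\end{theorem}

It rests on an estimate for the weights, whose proof we postpone to Section \ref{sec:weights}.

\begin{proposition}\label{prop:weights}
Let $E,E'$ be regular, possibly equal, and let $\delta_n\to0$. For real or complex Wigner matrices,
\[\max\big\{|W_{jk}-\mathbf 1_{j=k}\Gamma/\gamma|:\ |\lambda_j-E|\le\delta_n,\ |\lambda_k-E'|\le\delta_n\big\}\to0\]
in probability.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
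For $E=E_1$ and nonreal $w$, put
\[z=E+\frac w{\gamma n},\qquad y_j=\gamma n(\lambda_j-E),\qquad\sigma_n(w)=\frac{s_n(z)-\Re s_Q(E)}\gamma.\]
Then $\sigma_n(w)$ is $\sum_j(y_j-w)^{-1}$ plus a real constant. Define $\gamma_l$, $y_j^{(l)}$ and $\sigma_n^{(l)}$ in the same way at $E_l$.

\medskip\noindent\emph{Step 1: a priori bounds.}
By \eqref{eq:spec},
\[|G_{ab}(z)-G_{ab}(E+i/n)|\le C_w|G_{aa}(E+i/n)|^{1/2}|G_{bb}(E+i/n)|^{1/2}.\]
Proposition \ref{prop:local} therefore bounds $g(z)$, $\sigma_n(w)$ and $\sum_j|y_j-w|^{-2}$ in every $L^p$. Integrating \eqref{eq:mono} from $1/n$ to $\eta_*$ bounds $G_{ab}(z)$ by $C_p\log n$ in $L^p$. So for every $\epsilon>0$, with overwhelming probability,
\begin{equation}\label{eq:entries}
\max_{a,b}|G_{ab}(z)|\le n^\epsilon.
\end{equation}
For fixed large $h$ and all large $n$, the bound $\E\,\Im\sigma_n(ih)\le C$ gives
\begin{equation}\label{eq:tails}
\E\,\#\{j:|y_j|\le h\}\le Ch,\qquad\E\sum_{|y_j|>h}y_j^{-2}\le C/h.
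\end{equation}
The entries of $W_{jk}$ are $\langle u_k,r_{\alpha'}(X)^*r_\alpha(X)u_j\rangle$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\max_k\sum_j|W_{jk}|^2\le C(1+\|X\|)^C.
\end{equation}

The Nevanlinna functions $\sigma_n^{(l)}$ are tight for locally uniform convergence. Pass to a subsequence along which they converge jointly in law to functions $\sigma^{(l)}$, and write $\sigma=\sigma^{(1)}$. Their representing measures converge vaguely along with them. So the limits are particle-generated, and their values have all moments.

\medskip\noindent\emph{Step 2: integration by parts.}
This step follows the treatment of a single Wigner matrix in \cite{BH}. Let
\[\Phi=\Psi\prod_{h=1}^p\sigma_n(w_h).\]
Here $\Psi$ is a fixed smooth function of finitely many values of $\sigma_n^{(2)},\ldots,\sigma_n^{(\nu)}$, with values in $[1,2]$ and bounded derivatives. Let $\partial^i_{ab}$ denote differentiation in $(X_i)_{ab}$, with $(X_i)_{ba}$ regarded as a separate variable when $a\ne b$. Then
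\begin{equation}\label{eq:deriv}
\partial^i_{ab}G_{cc'}=G_{ca}K_iG_{bc'},\qquad\partial^i_{ab}s_n=n^{-1}\tr(K_i\,\partial_zG_{ba}).
\end{equation}
The trace of $(L(X)-zJ)G=1$ gives
\[0=d-\tr K(z)g+\frac1n\sum_{i,a,b}(X_i)_{ab}\tr K_iG_{ba}.\]
Multiply by $\Phi$ and take expectations. For $a\ne b$ and $F=\Phi\tr K_iG_{ba}$, Taylor's formula in the entry $(X_i)_{ab}$ yields
\[\E[(X_i)_{ab}F]=n^{-1}\E[\partial^i_{ba}F]+O(n^{-3/2+C\epsilon}).\]
To justify the remainder, note that $|(X_i)_{ab}|\le n^{-1/2+\epsilon}$ with overwhelming probability. By the resolvent identity, \eqref{eq:entries} then persists, up to a factor $2$, when this entry and its conjugate are multiplied by any $t\in[0,1]$. The first formula in \eqref{eq:deriv} bounds the second derivatives of $F$ along this segment by $n^{C\epsilon}$. On the exceptional event we use \eqref{eq:crude}.

The terms with $a=b$ contribute $O(n^{-1/2+C\epsilon})$ in total on both sides. Summing, we obtain
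\begin{equation}\label{eq:loop}
\E\Big[\big(d-\tr K(z)g+\tr gS[g]\big)\Phi+\frac1{n^2}\sum_{i,a,b}\tr(K_iG_{ba})\,\partial^i_{ba}\Phi\Big]\to0.
\end{equation}

\medskip\noindent\emph{Step 3: exchanging the weighted and unweighted transforms.}
Below, $o(1)$ denotes convergence to zero in probability. Let $\Delta(w)=g(z)-\sigma_n(w)\Gamma$. For fixed $t>0$, \eqref{eq:spec} gives
\[\Delta(w)-\Delta(it)=\sum_j(\gamma W_{jj}-\Gamma)\Big(\frac1{y_j-w}-\frac1{y_j-it}\Big).\]
The terms with $|y_j|\le h$ sum to $o(1)$, by Proposition \ref{prop:weights} and \eqref{eq:tails}. The others sum to $O(1/h)$ in probability. As $h$ is arbitrary, the whole sum is $o(1)$.

By Proposition \ref{prop:local}, $\limsup_n\E|\Delta(it)-\Re M|\le Ct^{-1/2}$ for large $t$. Letting $t\to\infty$, we conclude that
\[g(z)=\Re M+\sigma_n(w)\Gamma+o(1).\]
Substitute $\Re M+x\Gamma$ for $g$ in $d-\tr K(E)g+\tr gS[g]$. The result is a quadratic polynomial in $x$ with leading coefficient $\kappa$. It vanishes at $x=\pm i$, because $M$ and $M^*$ solve \eqref{eq:MDE}. Hence
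\begin{equation}\label{eq:quad}
d-\tr K(z)g+\tr gS[g]=\kappa\big(\sigma_n(w)^2+1\big)+o(1).
\end{equation}

\medskip\noindent\emph{Step 4: the derivative term.}
By the chain rule and $\overline{\sigma_n^{(l)}(w')}=\sigma_n^{(l)}(\bar w')$, it suffices to study
\[D_l=\frac1{n^2}\sum_{i,a,b}\tr(K_iG_{ba})\,\partial^i_{ba}\sigma_n^{(l)}(w').\]
Inserting \eqref{eq:spec} and \eqref{eq:deriv}, we find
\begin{equation}\label{eq:D}
D_l=\gamma\gamma_l\sum_{j,k}\frac{\tr W_{jk}S[W_{kj}]}{(y_j-w)(y_k^{(l)}-w')^2}+O\Big(\frac{(1+\|X\|)^C}n\sum_k|y_k^{(l)}-w'|^{-2}\Big),
\end{equation}
where the error comes from $N(X)$. By \eqref{eq:bessel}, $D_l$ is bounded in every $L^p$. By \eqref{eq:tails} and \eqref{eq:bessel}, the terms with $|y_j|>h$ or $|y_k^{(l)}|>h$ sum to $O(1/h)$ in probability. The number of remaining terms is tight, and Proposition \ref{prop:weights} applies to them. Thus $D_l=o(1)$ for $l\ne1$, and
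\[D_1=\kappa\sum_j\frac1{(y_j-w)(y_j-w')^2}+o(1)=\kappa\,\partial_{w'}\frac{\sigma_n(w)-\sigma_n(w')}{w-w'}+o(1).\]

\medskip\noindent\emph{Step 5: the limit.}
All terms in \eqref{eq:loop} are bounded in every $L^p$, so we may pass to the limit and divide by $\kappa$. We find that $\sigma$ satisfies \eqref{eq:BH} with $\beta=2$ under the probability measure with density $\Psi/\E\Psi$. By Theorem \ref{thm:BH}, its poles have the law $\Sine_2(1/\pi)$ under that measure. Since $\Psi$ is arbitrary, the poles have this law and are independent of $(\sigma^{(2)},\ldots,\sigma^{(\nu)})$. The same holds with any $E_l$ in place of $E_1$. This identifies every subsequential limit of the point processes, and undoing the dilations by $\gamma_l$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) By Theorem \ref{thm:known}(ii), $s_P$ continues analytically across the real axis outside a finite set. On each complementary interval its imaginary part is algebraic, so it vanishes identically or has finitely many zeros. With Theorem \ref{thm:known}(iv), this shows that all but finitely many points of the support are regular. Now apply Proposition \ref{prop:free} and Theorem \ref{thm:joint} with $Q=P$.

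(b) Let $\C[Q]$ be the centralizer of $P$. If $Q$ is a polynomial in $b$, then $b$ commutes with $P$, so $b\in\C[Q]$. Thus $Q$ is indecomposable. The centralizer is closed under adjoints, so $Q^*$ is an affine function of $Q$. Replacing $Q$ by a nonconstant one of $Q+Q^*$ and $i(Q-Q^*)$, we may assume $Q=Q^*$. Then $P=f(Q)$ with $f$ real.

Exclude the critical values of $f$, and the images under $f$ of the nonregular points of $\operatorname{supp}\mu_Q$. For any other $E$, the eigenvalues of $P(X)$ within $O(1/n)$ of $E$ come from eigenvalues $\lambda_j$ of $Q(X)$ within $O(1/n)$ of a real root $t$ of $f-E$. For these,
\[n(f(\lambda_j)-E)=f'(t)\,n(\lambda_j-t)+O(1/n).\]
By Theorem \ref{thm:known}(i), roots outside $\operatorname{supp}\mu_Q$ contribute nothing, with probability tending to one. Theorem \ref{thm:joint} applies to the other roots. Since $\Sine_2$ is invariant under reflection, the claim follows.
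\end{proof}

\section{Proof of the estimate for $W_{jk}$}\label{sec:weights}
We prove a version for two polynomials, which is needed for real matrices. Let $E,E'$ be regular for $Q,Q'$, whose pencils $L,L'$ have the same size. Let $\mathcal R$ be the span of all solutions of \eqref{eq:fixed}, where $M$ ranges over $M(E),M(E)^*$ and $M'$ over the corresponding two matrices for $(L',E')$. For a Hilbert space $\mathcal H$ and $v,v'\in\C^d\otimes\mathcal H$, let $W(v,v')$ be the matrix with $(\alpha,\alpha')$ entry $\langle v'_{\alpha'},v_\alpha\rangle$. Inner products are linear in the second argument, so $W_{jk}=W(v_j,v_k)$.

\begin{lemma}\label{lem:overlap}
Let $\delta_n\to0$. The distance from $W(r(X)u,r'(X)u')$ to $\mathcal R$ tends to zero in probability, uniformly over unit eigenvectors $u$ of $Q(X)$ and $u'$ of $Q'(X)$ with eigenvalues within $\delta_n$ of $E$ and $E'$ respectively.
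\end{lemma}

\begin{proof}
We first work on the Fock space. Consider bounded sequences of vectors $u,u'$ with $(Q(\xi)-E)u\to0$ and $(Q'(\xi)-E')u'\to0$. Write $\approx$ for equality up to a term tending to zero in norm. The vector $v=r(\xi)u$ satisfies $(L(\xi)-EJ)v\approx0$.

Put $\Lambda=\sum_iK_i\otimes\ell_i$, so that $\Lambda^*R\Lambda=S[R]$ for every $d\times d$ matrix $R$. Let $M$ be either $M(E)$ or $M(E)^*$. Equation \eqref{eq:MDE} gives a factorization of the kind used by Lehner \cite{L}:
\[L(\xi)-EJ=K(E)-\Lambda-\Lambda^*=(1-\Lambda^*M)(M^{-1}-\Lambda).\]
The matrix $\Sigma=S[\Gamma]$ satisfies $M\Sigma M^*=\Gamma$, so it is positive definite. Set
\[A=\Sigma^{-1/2}\Lambda^*M\Sigma^{1/2},\qquad v_M=\Sigma^{-1}(M^{-1}-\Lambda)v,\qquad y=\Sigma^{1/2}v_M.\]
Then $AA^*=1$, and the factorization gives $Ay\approx y$. Since
\[\|A^*y-y\|^2=2\|y\|^2-2\Re\langle y,Ay\rangle,\]
we also have $A^*y\approx y$. In other words,
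\begin{equation}\label{eq:wave}
v_M\approx M^*\Lambda v_M.
\end{equation}
Moreover, $(M(E)^*)^{-1}-M(E)^{-1}=2i\Sigma$, so
\[2iv=v_{M(E)^*}-v_{M(E)}.\]
Decompose $v'=r'(\xi)u'$ in the same way. By \eqref{eq:wave} and $\ell_i^*\ell_j=\delta_{ij}$, each of the four bounded matrices $R=W(v_M,v'_{M'})$ satisfies $R\approx\sum_iM^*K_iRK_i'M'$. Hence every limit point of $W(v,v')$ lies in $\mathcal R$.

We restate this as a norm estimate. Let $\varphi$ be a linear functional on $d\times d$ matrices that vanishes on $\mathcal R$. There is a polynomial $b$, a linear combination of the $r_{\alpha'}'^*r_\alpha$, such that $\varphi(W(ru,r'u'))=\langle u',bu\rangle$. Let $\chi_\delta:\R\to[0,1]$ be continuous, equal to $1$ on $[-\delta,\delta]$, and supported in $[-2\delta,2\delta]$. What we have proved implies
\[\lim_{\delta\to0}\big\|\chi_\delta(Q'(\xi)-E')\,b(\xi)\,\chi_\delta(Q(\xi)-E)\big\|=0.\]
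For fixed $\delta$, the same norm with $X$ in place of $\xi$ converges in probability to the displayed one, by Theorem \ref{thm:known}(i) and polynomial approximation of $\chi_\delta$. Once $\delta_n\le\delta$, it bounds $|\langle u',b(X)u\rangle|$ for all the eigenvectors in the lemma. Finitely many functionals $\varphi$ cut out $\mathcal R$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
Take $Q'=Q$. By Lemma \ref{lem:fixed}(c), $\mathcal R\subset\C\Gamma$. So $W_{jk}$ is uniformly close to a multiple of $\Gamma$. The multiple is determined by $\tr JW_{jk}=\langle u_k,u_j\rangle=\mathbf 1_{j=k}$ and $\tr J\Gamma=\gamma$.
\end{proof}

\section{Real symmetric matrices}\label{sec:real}
Let the $X_i$ be real, and let $Q=P$ be indecomposable. Bars denote conjugation of coefficients. The pencil $\bar L$ and the column $\bar r$ have the properties of Lemma \ref{lem:lin} for $\bar Q$, and the corresponding solution of \eqref{eq:MDE} is $M(z)^t$. Consider the linear system
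\begin{equation}\label{eq:conj}
(L-EJ)T=T'(\bar L-EJ)
\end{equation}
for constant matrices $T,T'$. Its coefficients are affine in $E$. So it has a nonzero solution either for finitely many real $E$, or for all of them.

In the first case we discard those energies, and put $\varepsilon=0$. In the second case, let $L-EJ$ be irreducible, and take a nonzero solution. Conjugating \eqref{eq:conj} gives $(L-EJ)T\bar T=T'\bar T'(L-EJ)$. By Lemma \ref{lem:schur}, $T\bar T$ is a nonzero scalar. It equals $\bar TT$, so it is real. Let $\varepsilon=\varepsilon(E)$ be its sign. This sign is locally constant in $E$, because limits of normalized solutions are solutions. We show that $\varepsilon=1,0,-1$ correspond to $\beta=1,2,4$.

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $E$ be regular and not discarded. The vectors $\bar u_k$ are eigenvectors of $\bar Q(X)$, with eigenvalues $\lambda_k$. Put
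\[\tilde W_{jk}=W(v_j,\bar v_k)=\sum_av_j(a)v_k(a)^t.\]
These matrices satisfy \eqref{eq:bessel}. Apply Lemma \ref{lem:overlap} with $Q'=\bar Q$ and $E'=E$. The space $\mathcal R$ is spanned by the solutions of
\[R=\sum_iM_1K_iRK_i^tM_2^t,\qquad M_1,M_2\in\{M,M^*\},\]
so it is closed under transposition. By Lemma \ref{lem:fixed}(b), each nonzero solution gives a solution of \eqref{eq:conj} with $T=R\bar\Gamma^{-1}$. If $\varepsilon=0$, then $\mathcal R=0$. Otherwise $\dim\mathcal R\le1$, so a nonzero $R\in\mathcal R$ satisfies $R^t=\pm R$. In that case $T\bar T=\pm(R\bar\Gamma^{-1}R^*)\Gamma^{-1}$, and taking traces shows that the sign is $\varepsilon$. Thus, uniformly for bounded $y_j$ and $y_k$,
\begin{equation}\label{eq:tilde}
\tilde W_{jk}=o(1)\quad\text{if }\varepsilon=0,\qquad\tilde W_{jk}^t=\varepsilon\tilde W_{jk}+o(1)\quad\text{if }\varepsilon=\pm1.
\end{equation}

Now repeat the proof of Theorem \ref{thm:joint} with $\nu=1$ and $\Psi=1$. The only change is that $\partial^i_{ba}$ becomes $\partial^i_{ba}+\partial^i_{ab}$ in Taylor's formula. This adds to \eqref{eq:loop} the term $A\Phi$, and a derivative term with $\tilde D$ in place of $D_1$, where
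\[A=\frac1{n^2}\sum_{i,a,b}\tr(K_iG_{ba}K_iG_{ba}),\qquad\tilde D=\frac1{n^2}\sum_{i,a,b}\tr(K_iG_{ba})\,\partial^i_{ab}\sigma_n(w').\]
We compare $A$ with $B=n^{-2}\sum_{i,a,b}(\tr K_iG_{ba})^2$. Put
\[a_{jk}=\sum_i\tr(\tilde W_{jk}^*K_i\tilde W_{jk}^tK_i^t),\qquad b_{jk}=\sum_i\tr(\tilde W_{jk}^*K_i\tilde W_{jk}K_i^t).\]
By \eqref{eq:spec}, the quantities $A$, $B$ and $\tilde D$ equal, respectively,
\[\sum_{j,k}\frac{\gamma^2a_{jk}}{(y_j-w)(y_k-w)},\quad\sum_{j,k}\frac{\gamma^2b_{jk}}{(y_j-w)(y_k-w)},\quad\sum_{j,k}\frac{\gamma^2b_{jk}}{(y_j-w)(y_k-w')^2},\]
up to terms containing $N(X)$. Those terms are $O(n^{-1/2})$ in every $L^p$, because $N(X)$ has Hilbert--Schmidt norm $O(\sqrt n)$, while $G$ and $n^{-1}\partial_zG$ have Hilbert--Schmidt norm $O(n)$. By \eqref{eq:tails}, \eqref{eq:bessel} and the Cauchy--Schwarz inequality, the three sums are bounded in every $L^p$. For the same reason, restricting them to $|y_j|,|y_k|\le h$ causes an error $O(h^{-1/2})$ in probability.

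If $\varepsilon=0$, then $A$ and $\tilde D$ are $o(1)$ by \eqref{eq:tilde}. We obtain \eqref{eq:BH} with $\beta=2$.

Let $\varepsilon=\pm1$. Then \eqref{eq:tilde} gives $A=\varepsilon B+o(1)$. For real $t$ near $E$, equations \eqref{eq:conj} and \eqref{eq:det} give
\[\det(Q(Y)-t)=c(t)^n\det(\bar Q(Y)-t)\]
for all complex tuples $Y$. Taking $n=1$ and $Y=0$ shows that $c(t)=1$ for $t\ne Q(0)$. Since $\bar Q(Y)^t=Q(Y^t)$, we conclude that
\begin{equation}\label{eq:iso}
\det(Q(Y)-z)=\det(\bar Q(Y)-z)=\det(Q(Y^t)-z)\quad\text{for all }Y,z.
\end{equation}
Therefore $\tr K_iG_{ba}=-\partial^i_{ab}\log\det(Q(X)-z)$ is symmetric in $a,b$. It follows that $\tilde D=D_1$. It also follows, using Proposition \ref{prop:weights}, that
\[B=\gamma^2\sum_{j,k}\frac{\tr W_{jk}S[W_{kj}]}{(y_j-w)(y_k-w)}+o(1)=\kappa\sigma_n'(w)+o(1).\]
So $\sigma$ satisfies \eqref{eq:BH} with $\varepsilon$ in place of $(2-\beta)/\beta$ and $2$ in place of $2/\beta$. For $\varepsilon=1$ this is the case $\beta=1$. If $Q$ has real coefficients, then $T=T'=1$ solves \eqref{eq:conj}, so $\varepsilon=1$ at every regular energy.

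For $\varepsilon=-1$, the function $w\mapsto\sigma(2w)$ satisfies \eqref{eq:BH} with $\beta=4$. We check that it is particle-generated. For $\lambda$ near $E$, let $T$ solve \eqref{eq:conj} at $\lambda$. The antilinear map $v\mapsto T\bar v$ preserves $\ker(L(X)-\lambda J)$, and its square is a negative scalar. This kernel therefore has even dimension. So all eigenvalues of $Q(X)$ near $E$ have even multiplicity, and so do the poles of $\sigma$. Theorem \ref{thm:BH} now gives the stated limit in each of the three cases.

It remains to give examples. The polynomial $x_1x_2+x_2x_1$ has $\varepsilon=1$. The polynomial $i[x_1,x_2]$ has $\varepsilon=0$. Indeed, here $\bar Q=-Q$, and \eqref{eq:iso} fails because every traceless matrix is a commutator. Finally, let $Q=bb^*$ with $b=[x_1,x_2]+i[x_3,x_4]$. It is indecomposable, since $b^*$ is not a multiple of $b$, so that $Q$ is not a multiple of a square. The matrix $b(X)$ is antisymmetric, so its nonzero singular values have even multiplicity. The processes $\Sine_1$ and $\Sine_2$ have no multiple points, and hence the third case occurs.
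\end{proof}

\section{Appendix}
We prove Lemma \ref{lem:lin}. Linearization entered random matrix theory in \cite{HT}. The construction below is the classical minimal realization, in Hermitian form; compare \cite{HMV} and \cite{EKN}. The link between irreducible polynomials and irreducible pencils is due to Cohn \cite{C} and to Helton, Klep and Vol\v{c}i\v{c} \cite{HKV}. We give a direct proof of the version used here.

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Write a polynomial as $a=\sum_\omega a_\omega\omega$, summed over words, and let $\omega^*$ be the reversed word. Put $\partial_\omega a=\sum_{\omega'}a_{\omega\omega'}\omega'$ and $\partial_i=\partial_{x_i}$. Then
\begin{equation}\label{eq:taylor}
a=a(0)+\sum_ix_i\partial_ia.
\end{equation}
Let $V$ be the span of the $\partial_\omega Q$ with $\omega$ nonempty. It contains $1$, and its elements have degree less than $\deg Q$. Put $d=\dim V$, $H=V\oplus\C Q$ and $H_0=\{a\in H:a(0)=0\}$. Choose a basis $r_1=1,r_2,\ldots,r_d$ of $V$ with $r_\alpha(0)=0$ for $\alpha\ge2$, real if $Q$ is real. Then $b_1=Q-Q(0)$ and $b_\alpha=r_\alpha$, $\alpha\ge2$, form a basis of $H_0$. Define matrices $A_i$ by $\partial_ib=A_ir$, and set
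\[\tilde L=\operatorname{diag}(Q(0),-1,\ldots,-1)+\sum_iA_ix_i.\]
By \eqref{eq:taylor}, $\tilde Lr=Qe_1$.

\medskip\noindent\emph{Hermitian form.}
Define a form on $H$, linear in the first argument, by
\[h(\partial_\omega Q,\partial_{\omega'}Q)=Q_{\omega\omega'^*}.\]
The right side has Hermitian symmetry because $Q=Q^*$, and it is the coefficient of $\omega'^*$ in the first argument. So $h$ is well defined, Hermitian and nondegenerate. From the definition,
\[h(\partial_ia,a')=h(a,\partial_ia'),\qquad h(a,Q)=a(0),\qquad h(1,V)=0.\]
The matrix $D=(h(r_\alpha,b_{\alpha'}))$ is therefore Hermitian and has the block form $1\oplus\hat D$. It is invertible, since an element of $V$ orthogonal to $H_0$ is orthogonal to $H_0+\C=H$. The matrices $A_iD=(h(\partial_ib_\alpha,b_{\alpha'}))$ are Hermitian. Hence $\tilde LD$ and $L=D^{-1}\tilde L$ have Hermitian coefficients. Moreover, $Lr=Qe_1$ and $L-zJ=D^{-1}(\tilde L-zJ)$.

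\medskip\noindent\emph{Inverse and determinant.}
The lower right $(d-1)\times(d-1)$ blocks of the $A_i$ represent the maps $a\mapsto\partial_ia-(\partial_ia)(0)$ on $V\cap H_0$. These lower the degree, so they are strictly triangular in a common basis. The lower right block $\hat L$ of $L$ thus has a polynomial inverse, and $\det\hat L(Y)=\det(-\hat D^{-1})^n$. The identity $Lr=Qe_1$ shows that the Schur complement of $\hat L$ in $L-zJ$ is $Q-z$. This gives \eqref{eq:lin} with $N=0\oplus\hat L^{-1}$, as well as \eqref{eq:det} and the statement on kernels.

\medskip\noindent\emph{Irreducibility.}
Let $Q-E$ be irreducible. Since $L-EJ$ has Hermitian coefficients, it suffices to verify the dimension inequality for the coefficients of $\tilde L-EJ$ acting on row vectors. They represent the following maps from $H_0$ to $V$:
\[a\mapsto\partial_ia,\qquad a\mapsto c(a)(Q-E)-a,\]
where $c(a)$ is the coordinate of $a$ along $b_1$. Suppose that they map a subspace $U\ne0$ into a subspace $U'\subset V$ with $\dim U'\le\dim U$. We must show that $U=H_0$.

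The space $Z=U'\oplus\C(Q-E)$ contains $U$, with codimension at most one. Let $q$ be a nonzero element of $Z$ of least degree. By \eqref{eq:taylor}, every nonzero $a\in U$ has a nonzero derivative $\partial_ia\in U'$, of smaller degree. Hence $q\notin U$ and $\deg q<\deg Q$. In particular $Z=U\oplus\C q$.

Every nonzero $y\in Z$ can now be written as
\[y=cq+\sum_ix_i\partial_ia,\qquad a\in U,\quad\deg a\le\deg y.\]
The $\partial_ia$ lie in $Z$ and have smaller degree than $y$. By induction on the degree, every element of $Z$ has $q$ as a right factor. This applies to $Q-E$, so $q$ is constant. Then $Z=U\oplus\C$ contains $Q$ and is stable under every $\partial_i$. Thus $Z=H$ and $U=H_0$.
\end{proof}

\end{document}
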